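\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\Prob}{\mathop{\mathbf{Pr}}}
\newcommand{\Var}{\mathop{\mathbf{Var}}\nolimits}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\bn}{\{-1,1\}^n}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ph}[1]{\|#1\|_{\Phi}}
\newcommand{\bu}{\bm{u}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\bh}{\bm{h}}
\newcommand{\bR}{\bm{R}}
\newcommand{\bsig}{\bm{\sigma}}
\newcommand{\pparagraph}[1]{\medskip\noindent{\bf #1}}

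\begin{document}

\title{Fooling Polytopes by Fooling Halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a pseudorandom generator that $\delta$-fools intersections of $m$ arbitrary halfspaces over $\{0,1\}^n$ with seed length $O(\log n)+\tilde O(\log^3 m/\delta^2)$. The generator of O'Donnell, Servedio, and Tan uses more than $(\log m)^{6}\delta^{-2}\cdot\log n$ bits. Our main step is a black-box reduction: every distribution that fools single halfspaces to error $n^{-4}\exp(-\tilde O(\log^3 m/\delta^2))$ also $\delta$-fools $m$-facet polytopes.
\end{abstract}

\section{Introduction}

A pseudorandom generator (PRG) for a class of Boolean functions is a small explicit sample of the cube on which every function in the class has about the right acceptance probability. For single halfspaces the problem of building one is nearly closed. Gopalan, Kane, and Meka~\cite{GKM15} achieve error $\gamma$ with seed length $\tilde O(\log(n/\gamma))$.

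Much less is known for intersections of $m$ halfspaces, which we also call \emph{$m$-facet polytopes}. These are the feasible sets of $\{0,1\}$-integer programs with $m$ constraints, and they include all $m$-clause CNF formulas. This paper gives a shorter seed for this class, by showing that a sufficiently accurate generator for one halfspace already fools it.

\subsection{Prior work on PRGs for polytopes}

Gopalan, O'Donnell, Wu, and Zuckerman~\cite{GOWZ10} fool arbitrary polytopes, with a seed that grows at least linearly in $m$. Polylogarithmic dependence on $m$ was first obtained for special classes: regular halfspaces~\cite{HKM12} and halfspaces of small integer weight~\cite{ST17}. O'Donnell, Servedio, and Tan~\cite{OST19} removed all assumptions on the weights. For each constant $c>0$, their seed length is
\[
\tilde O\Big(\frac{(\log m)^{6+c}}{\delta^{2+c}}\Big)\cdot\log n+\tilde O\Big(\frac{(\log m)^{7+c}}{\delta^{2+c}}\Big).
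\]
Qin, Yao, Zhao, and Zhou~\cite{QYZZ26} recently extended that generator to thresholds of halfspaces, with essentially the same exponents. Kabanets et al.~\cite{KKLMO20} obtain logarithmic dependence on $1/\delta$, at the price of polynomial dependence on $n$ and $m$.

In Gaussian space, Chattopadhyay, De, and Servedio~\cite{CDS19} achieve seed length $O(\log n)+\poly(\log m,1/\delta)$. To our knowledge, no bound of this additive form has appeared for the cube.

\subsection{This work: A shorter seed for general polytopes}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|l|}
\hline
Reference & Function class & Seed length\\ \hline
\cite{DETT10} & $m$-clause CNFs & $O(\log n)+\tilde O(\log^2(m/\delta))$\\ \hline
\cite{GOWZ10} & $m$-facet polytopes & $O((m\log(m/\delta)+\log n)\log(m/\delta))$\\ \hline
\cite{KKLMO20} & $m$-facet polytopes & $O(n^{1/2}m^{1/4}\log n\log(n/\delta))$\\ \hline
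\cite{OST19} & $m$-facet polytopes & $\tilde O(\log^{6+c}m/\delta^{2+c})\cdot\log(nm)$\\ \hline\hline
{\bf This work} & $m$-facet polytopes & $O(\log n)+\tilde O(\log^3m/\delta^2)$\\ \hline
\end{tabular}
\caption{PRGs over the Boolean cube with error $\delta$.}
\label{tab}
\end{table}

In the next two statements $n,m\ge2$, $\delta\in(0,1/2)$, and $M=\log^3(m/\delta)/\delta^2$.

\begin{theorem}[PRG for polytopes]\label{thm:main}
Intersections of $m$ halfspaces over $\{0,1\}^n$ are $\delta$-fooled by an explicit generator with seed length
\[
O(\log n+M\log^3M)=O(\log n)+\tilde O\Big(\frac{\log^3m}{\delta^2}\Big).
\]
\end{theorem}

This improves~\cite{OST19} in all three parameters; see Table~\ref{tab}. The dependence on $n$ becomes additive, which is optimal. The exponent of $\log m$ drops from $6+c$ to $3$, and that of $1/\delta$ from $2+c$ to $2$.

Enumerating seeds estimates the fraction of feasible points of a $\{0,1\}$-integer program to within $\pm\delta$, deterministically, using $\poly(n)\cdot2^{\tilde O(\log^3m/\delta^2)}$ feasibility tests. For constant $\delta$ and $c>0$, this is polynomial time for up to $\exp((\log n)^{1/3-c})$ constraints.

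Most of our work goes into the following reduction.

\begin{theorem}[From halfspaces to polytopes]\label{thm:blackbox}
There is a universal constant $C$ such that every distribution on $\{0,1\}^n$ that fools all halfspaces to error $n^{-4}2^{-CM\log M}$ also $\delta$-fools all intersections of $m$ halfspaces.
\end{theorem}

\begin{remark}[What we do not prove]
A random sample gives a non-explicit generator with seed length $O(\log(nm/\delta))$. We do not match this, and our seed length is still polynomial in $1/\delta$. For $\delta<1/4$, any seed length $r$ must satisfy $2^r\ge n$. Otherwise the outputs, viewed in $\bn$, lie on a hyperplane through the origin and miss an open halfspace of measure at least $1/4$. It must also satisfy $2^r>m$ when $m\le2^{n-1}$, since otherwise each output can be cut off by its own facet. So for constant error, the remaining gap is between $\log m$ and $\tilde O(\log^3m)$.
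\end{remark}

\section{Overview of our proof}

\subsection{Background: the \cite{OST19} analysis}

The analysis of~\cite{OST19} replaces the polytope by a smooth proxy and splits each facet into a short head and a regular tail. It then swaps uniform bits for pseudorandom ones, one bucket at a time. Every bucket receives its own seed, and a bucket must be small enough for a Taylor expansion of the proxy to converge. Thus each polylogarithmic loss in the smoothing or in the regularity is paid for in the number of buckets, and each bucket costs a multiple of $\log n$ bits.

\subsection{Some key ingredients in our analysis}

We place the polytope between two linear combinations of the functions $x\mapsto e^{i\ip\xi x}$. The total weight of the coefficients is what we call the \emph{phase norm}. Each such exponential depends on one linear form, so it is fooled by any generator for halfspaces. The seed length is then roughly the \emph{logarithm} of the phase norm. Heads and tails still appear, but they affect only the base of an exponential.

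\pparagraph{Step 1: Anticoncentration for a softmax.}
Our proxy is $1/(1+\sum_jZ_j)$, where $Z_j$ is the exponential of the $j$-th affine form. We scale each form so that its coefficients satisfy $\sum_t\tanh^2a_t=K$, where $K\approx\log^3m/\delta^2$. A single one-coordinate calculation shows that the proxy is close to the polytope. It also shows that the mean of the proxy barely moves when each $Z_j$ is averaged over a random $p$ fraction of the coordinates, for $p\approx\delta^2/\log^2m$. This calculation needs no regularity.

\pparagraph{Step 2: Small phase norm.}
Averaging over the random set of coordinates gives functions that are $\poly(\delta/m)$-close in $L_2$ to degree $k\approx(\log m)/p$. Fooling arbitrary polynomials of degree $k$ would cost about $k\log n$ bits. We show that the low-degree part of a softmax is close to a function of phase norm $2^{O(k\log k)}$, independently of $n$. To do so we first treat the softmax under very heavy noise, where a switching lemma applies. We then recover the low-degree part by interpolating in the noise rate.

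\pparagraph{Step 3: Sandwiching.}
We convert these $L_2$ approximations into pointwise bounds by squaring them and multiplying by the indicators of the facets. Arithmetic means of the $Z_j$ give the lower bound, and harmonic means give the upper bound. This proves Theorem~\ref{thm:blackbox}. A preliminary hashing step, which reduces the dimension to $\poly(m/\delta)$, then gives Theorem~\ref{thm:main}.

\subsection{Relation to earlier techniques}

Step 1 is a smooth counterpart of Kane's average sensitivity argument~\cite{Kane14} and of the Littlewood--Offord theorem for polytopes in~\cite{OST19}. Softmax smoothing is standard in high-dimensional central limit theorems~\cite{CCK13}. Our arithmetic means are pessimistic estimators in the sense of Raghavan~\cite{Rag88}.

Bounding a coefficient norm through the switching lemma goes back to Mansour~\cite{Man95}, and was used to fool CNFs in~\cite{DETT10}. Recovering Fourier levels from the noise operator by univariate polynomial bounds is used in~\cite{CGLLS21}. The squaring trick of Step 3 comes from Bazzi~\cite{Baz09} and Razborov~\cite{Raz09}.

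The link between halfspaces and the functions $e^{i\ip\xi x}$ is due to~\cite{GKM15}; a related notion of phase weight appears in~\cite{Phase26}. The hashing step is the CountSketch map~\cite{CCF04}. It plays the role that the Johnson--Lindenstrauss transform plays in~\cite{CDS19}, and it isolates large coordinates as in~\cite{GOWZ10}.

\section{Preliminaries}

From now on the cube is $\bn$, and $\bu$ is a uniform point of it. We write $\E[f]$ for $\E[f(\bu)]$ and $\|f\|_2$ for $\E[|f|^2]^{1/2}$. A random string $\bz$ \emph{$\delta$-fools} $f$ if $|\E[f(\bz)]-\E[f]|\le\delta$. A generator is \emph{explicit} if it runs in time $\poly(n)$.

The part of the Fourier expansion of $f$ of degree at most $k$ is $f^{\le k}$. The noise operator $T_\rho$ multiplies the part of degree $l$ by $\rho^l$. A \emph{$\rho$-random subset} of $[n]$ contains each element independently with probability $\rho$. A \emph{$\rho$-random restriction} leaves such a subset free and fixes the other coordinates uniformly. We view restricted functions as functions on the whole cube, so that $T_\rho f$ is the average of the $\rho$-random restrictions of $f$.

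\subsection{The phase norm}

\begin{definition}
The \emph{phase norm} $\ph f$ of $f:\bn\to\mathbb C$ is the infimum of $\sum_r|c_r|$ over all finite representations $f(x)=\sum_rc_re^{i\ip{\xi_r}x}$ with $c_r\in\mathbb C$ and $\xi_r\in\R^n$.
\end{definition}

Since $x_t=-ie^{i\pi x_t/2}$, every function has such a representation. The following properties are immediate.

\begin{fact}\label{fact:norm}
The phase norm is a norm, with $\|f\|_\infty\le\ph f$ and $\ph{fg}\le\ph f\ph g$. The indicator of a subcube has phase norm at most $1$. Restrictions do not increase the phase norm, and hence neither does $T_\rho$ for $\rho\in[0,1]$.
\end{fact}

The next fact says that halfspaces and exponentials are interchangeable, up to polynomial factors.

\begin{fact}[cf.~\cite{GKM15}]\label{fact:half}
\begin{enumerate}
\item Every halfspace has phase norm $O(n\log 2n)$.
\item If $\bz$ $\gamma$-fools all halfspaces, then it $(2\pi n\gamma\ph f)$-fools every $f$.
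\end{enumerate}
\end{fact}

\begin{proof}
Every halfspace can be written with an integer weight vector $a$ satisfying $\|a\|_1\le W$, for an integer $W=2^{O(n\log2n)}$~\cite{Mur71}. It is then the indicator of an interval of $\mathbb Z_{2W+1}$, evaluated at $\ip ax$. For $0<|r|\le W$, the $r$-th Fourier coefficient of an interval has modulus at most $1/(2|r|)$. Summing gives Item~1.

For Item~2 it suffices to treat $f(x)=e^{i\ip\xi x}$ with $\xi\in[-\pi,\pi]^n$. The variables $\ip\xi\bz$ and $\ip\xi\bu$ lie in $[-\pi n,\pi n]$, and their distribution functions differ by at most $\gamma$. Now integrate by parts.
\end{proof}

\subsection{Pseudorandomness preliminaries}

We use two known theorems.

\begin{theorem}[\cite{GKM15}]\label{thm:gkm}
There is an explicit generator that $\gamma$-fools all halfspaces over $\bn$ with seed length $O(\log(n/\gamma)\cdot(\log\log(n/\gamma))^2)$.
\end{theorem}

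Consider an ordered list of conjunctions, one of which holds at each point. Its \emph{canonical decision tree} repeatedly takes the first conjunction not yet falsified and queries its unset variables. The tree stops when that conjunction is satisfied, so each leaf determines the first satisfied conjunction. The usual encoding proof of H{\aa}stad's switching lemma bounds the depth of this tree.

\begin{theorem}[\cite{Has86}; see \cite{Bea94,Tha22} for this form]\label{thm:switch}
There is a universal constant $C_0\ge1$ with the following property. If all conjunctions have width at most $w$, then after a $\rho$-random restriction the canonical decision tree has depth at least $d$ with probability at most $(C_0\rho w)^d$.
\end{theorem}

\section{Our PRG}\label{sec:prg}

\begin{definition}[Our generator]
Given parameters $B$ and $\gamma$, draw independently
\begin{itemize}
\item[$\circ$] a pairwise uniform hash function $\bh:[n]\to[B]$;
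\item[$\circ$] a $4$-wise uniform string $\bsig\in\bn$;
\item[$\circ$] a string $\by\in\bits^B$ from the generator of Theorem~\ref{thm:gkm} with error $\gamma$.
\end{itemize}
The output is the string $\bz$ with $\bz_t=\bsig_t\,\by_{\bh(t)}$.
\end{definition}

\subsection{Setting of parameters}\label{sec:params}

For the rest of the paper, fix $m\ge2$ and $\eps\in(0,1/4]$. Our final error will be $O(\eps)$. Put
\[
L=\ln\frac m{\eps^2},\qquad K=\frac{L^3}{\eps^2},\qquad p=\frac{\eps^2}{L^2},\qquad k=\lceil4K\rceil .
\]
Note that $\ln(m+1)\le L$ and $pK=L$. Let $B$ be the least power of two that is at least $(2mK/\eps)^8$. Let $\gamma=B^{-4}2^{-C_1K\log K}$, where $C_1$ is a sufficiently large constant.

There are two degenerate cases. If $n\le K\log^3K$, we output a uniform string. Otherwise, if $n\le B$, we skip the hashing and output the string of Theorem~\ref{thm:gkm} on $n$ coordinates with error $\gamma$.

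\pparagraph{Our seed length.}
Standard constructions produce $\bh$ and $\bsig$ from $O(\log n+\log B)$ bits. Since $\log B=O(L)$, we have $\log(B/\gamma)=O(K\log K)$. The total seed length is therefore
\begin{equation}\label{eq:seed}
O(\log n+K\log^3K).
\end{equation}

\section{Reduction to a sandwiching theorem}

The main results follow from two statements, proved in Sections~\ref{sec:sandwich} and~\ref{sec:hash} respectively.

\begin{theorem}[Sandwiching with small phase norm]\label{thm:sandwich}
For every $n$ and every $m$-facet polytope $P\subseteq\bn$, there are real functions $f_-\le\Ind_P\le f_+$ with
\[
\E[f_+-f_-]\le30\eps\qquad\text{and}\qquad\ph{f_\pm}\le n^3\,2^{O(K\log K)}.
\]
\end{theorem}

\begin{lemma}[Hashing preserves volume]\label{lem:hash}
Suppose $n>K$. Let $\by'\in\bits^B$ be uniform and independent of $\bh$ and $\bsig$, and put $\bz'_t=\bsig_t\,\by'_{\bh(t)}$. Then $\bz'$ $O(\eps)$-fools every $m$-facet polytope.
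\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:blackbox} assuming Theorem~\ref{thm:sandwich} and Lemma~\ref{lem:hash}]
Take $\eps$ to be a small constant multiple of $\delta$, so that $K=\Theta(M)$. Suppose a distribution on $\bn$ fools halfspaces to error $n^{-4}2^{-C_1K\log K}$. By Fact~\ref{fact:half} it $\eps$-fools both $f_-$ and $f_+$, provided $C_1$ is large enough. It therefore $31\eps$-fools $P$. This proves Theorem~\ref{thm:blackbox}, and also Theorem~\ref{thm:main} in the case $n\le B$.

Now let $n>B$. For each fixed $h$ and $\sigma$, the set of $y\in\bits^B$ with $(\sigma_ty_{h(t)})_t\in P$ is an $m$-facet polytope. By the previous paragraph in dimension $B$, the probabilities that $\bz$ and $\bz'$ lie in $P$ differ by at most $31\eps$. Lemma~\ref{lem:hash} and~\eqref{eq:seed} complete the proof.
\end{proof}

\section{The softmax mollifier and its properties}\label{sec:softmax}

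\begin{definition}[Softmax system]
A \emph{system} consists of vectors $a_1,\dots,a_m\in\R^n$ and positive numbers $c_1,\dots,c_m$. With $a_0=0$ and $c_0=1$, it defines
\[
Z_j(x)=c_je^{\ip{a_j}x},\qquad\Psi_j(x)=\frac{Z_j(x)}{Z_0(x)+\dots+Z_m(x)}\qquad(0\le j\le m).
\]
The \emph{steepness} of row $j$ is $\sum_{t=1}^n\tanh^2a_{jt}$. The system is \emph{$K$-bounded} if every row has steepness at most $K$.
\end{definition}

\begin{definition}[Averaged systems]
For $R\subseteq[n]$, let
\[
Z_j^{\uparrow R}=\E_{x_R}[Z_j],\qquad Z_j^{\downarrow R}=\frac1{\E_{x_R}[1/Z_j]},
\]
where the coordinates in $R$ are averaged uniformly. Write $\Psi_j^{\uparrow R}$ and $\Psi_j^{\downarrow R}$ for the corresponding normalized functions.
\end{definition}

These two operations replace the factor $e^{a_{jt}x_t}$, for each $t\in R$, by $\cosh a_{jt}$ and by $1/\cosh a_{jt}$ respectively. Each therefore takes a $K$-bounded system to a $K$-bounded system that does not depend on $x_R$.

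\subsection{Boolean anticoncentration for softmax systems}

\begin{lemma}\label{lem:key}
Let $D=\sqrt{2KL}$. Every $K$-bounded system satisfies
\begin{align}
\sum_{t=1}^n\E\Big[\Psi_0\sum_{j=1}^m\Psi_j\tanh^2a_{jt}\Big]&\le2D,\label{eq:key1}\\
\sum_{t=1}^n\big|\E[\Psi_0^{\star\{t\}}]-\E[\Psi_0]\big|&\le D\qquad\text{for }\star\in\{\uparrow,\downarrow\}.\label{eq:key2}
\end{align}
\end{lemma}

\begin{proof}
Fix $t$ and the values of all coordinates other than $t$. Put $\tau_j=\tanh a_{jt}$ and $\omega_j=\Psi_j^{\uparrow\{t\}}$. Then $\omega$ is a probability vector on $\{0,\dots,m\}$, and $\tau_0=0$. Define
\[
\mu_1=\sum_j\omega_j\tau_j,\qquad\mu_2=\sum_j\omega_j\tau_j^2,\qquad V_t=\frac{\mu_2-\mu_1^2}{1-\mu_1^2}.
\]
Since $e^{\pm a}=(1\pm\tanh a)\cosh a$, the value of $\Psi_j$ at $x_t=\pm1$ is
\[
\Psi_j^\pm=\omega_j\,\frac{1\pm\tau_j}{1\pm\mu_1}.
\]
It follows that
\[
\E_{x_t}\Big[x_t\sum_j\Psi_j\tau_j\Big]=\frac12\Big(\frac{\mu_1+\mu_2}{1+\mu_1}-\frac{\mu_1-\mu_2}{1-\mu_1}\Big)=V_t.
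\]
Average over the other coordinates and sum over $t$. This gives
\begin{equation}\label{eq:V}
\sum_t\E[V_t]=\E\Big[\sum_j\Psi_j(\bu)\sum_t\bu_t\tanh a_{jt}\Big]\le\E\Big[\max_{0\le j\le m}\sum_t\bu_t\tanh a_{jt}\Big]\le D.
\end{equation}
The last step is the standard bound $\sqrt{2K\ln(m+1)}$ on the expected maximum of $m+1$ Rademacher sums of variance at most $K$. It remains to bound the $t$-th terms of~\eqref{eq:key1} and~\eqref{eq:key2} in terms of $V_t$.

Because $\tau_0=0$, every probability vector $q$ satisfies
\[
\Var_q(\tau)=\sum_{i<j}q_iq_j(\tau_i-\tau_j)^2\ge q_0\sum_jq_j\tau_j^2.
\]
Moreover,
\[
\Var_{\Psi^\pm}(\tau)\le\sum_j\Psi_j^\pm(\tau_j-\mu_1)^2\le\frac{2(\mu_2-\mu_1^2)}{1\pm\mu_1}=2(1\mp\mu_1)V_t.
\]
Averaging over the sign gives $\E_{x_t}[\Psi_0\sum_j\Psi_j\tau_j^2]\le2V_t$. Together with~\eqref{eq:V}, this proves~\eqref{eq:key1}.

For~\eqref{eq:key2}, note that $Z_j^{\downarrow\{t\}}=(1-\tau_j^2)Z_j^{\uparrow\{t\}}$. Hence
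\[
\Psi_0^{\uparrow\{t\}}=\omega_0,\qquad\E_{x_t}[\Psi_0]=\frac{\omega_0}{1-\mu_1^2},\qquad\Psi_0^{\downarrow\{t\}}=\frac{\omega_0}{1-\mu_2}.
\]
The second quantity exceeds the first by $\omega_0\mu_1^2/(1-\mu_1^2)$. This lies in $[0,V_t]$, since $\mu_2-\mu_1^2\ge\omega_0(\tau_0-\mu_1)^2$. The third exceeds the second by $\omega_0V_t/(1-\mu_2)$. This also lies in $[0,V_t]$, since $1-\mu_2\ge\omega_0$. Now apply~\eqref{eq:V}.
\end{proof}

\begin{corollary}[Averaging is harmless]\label{cor:avg}
Let $\bR$ be a $p$-random subset of $[n]$. For every $K$-bounded system and $\star\in\{\uparrow,\downarrow\}$,
\[
\big|\E_{\bR}\E[\Psi_0^{\star\bR}]-\E[\Psi_0]\big|\le3\eps.
\]
\end{corollary}

\begin{proof}
Let $\varphi(R)=\E[\Psi_0^{\star R}]$. Applying~\eqref{eq:key2} to the system averaged over $R$ gives
\[
\sum_{t\notin R}|\varphi(R\cup\{t\})-\varphi(R)|\le D.
\]
If $\bR_s$ is an $s$-random subset, then
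\[
\frac d{ds}\E[\varphi(\bR_s)]=\frac1{1-s}\E\sum_{t\notin\bR_s}\big(\varphi(\bR_s\cup\{t\})-\varphi(\bR_s)\big).
\]
Integrating from $0$ to $p\le1/2$ gives the bound $2pD=2\sqrt2\,\eps$.
\end{proof}

\subsection{Inner and outer mollifiers for a polytope}\label{sec:moll}

Let $P$ be an $m$-facet polytope, and suppose $n>K$. We may write
\[
P=\{x:\ell_j(x)\le0\text{ for all }j\in[m]\},\qquad\ell_j(x)=\ip{a_j}x-b_j,
\]
with every row of steepness exactly $K$. To arrange this, first perturb each inequality, without changing its Boolean solutions, so that all its coefficients are nonzero. Then multiply it by a positive scalar. As the scalar grows, the steepness rises continuously from $0$ towards $n$.

For $s\in\R$, the \emph{system with shift $s$} has $Z_j=e^{\ell_j+s}$ for $j\in[m]$. We write $\Psi_0^{(s)}$ for its function $\Psi_0$.

\begin{lemma}\label{lem:moll}
We have $\Psi_0^{(L)}-\eps^2\le\Ind_P\le\Psi_0^{(-L)}+\eps^2$ pointwise. Moreover,
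\[
\E[\Psi_0^{(L)}]\ge\E[\Ind_P]-7\eps\qquad\text{and}\qquad\E[\Psi_0^{(-L)}]\le\E[\Ind_P]+7\eps.
\]
\end{lemma}

\begin{proof}
Outside $P$ we have $\Psi_0^{(L)}\le e^{-L}\le\eps^2$. On $P$ we have $\Psi_0^{(-L)}\ge1-me^{-L}=1-\eps^2$. This gives the pointwise bounds.

Every row has steepness exactly $K$, so the left side of~\eqref{eq:key1} equals $K\E[\Psi_0(1-\Psi_0)]$. Hence
\[
-\frac d{ds}\E[\Psi_0^{(s)}]=\E[\Psi_0^{(s)}(1-\Psi_0^{(s)})]\le\frac{2D}K=\frac{2\sqrt2\,\eps}L.
\]
Therefore $\E[\Psi_0^{(-L)}]-\E[\Psi_0^{(L)}]\le6\eps$. Combining this with the pointwise bounds finishes the proof.
\end{proof}

\section{Approximating a softmax with small phase norm}\label{sec:approx}

This section proves the following theorem, which is Step 2 of the overview.

\begin{theorem}\label{thm:approx}
Fix a $K$-bounded system, an index $j\in\{0,\dots,m\}$, and $\star\in\{\uparrow,\downarrow\}$. Let $Q=\E_{\bR}[\Psi_j^{\star\bR}]$, where $\bR$ is a $p$-random subset of $[n]$. Then there is a real function $q$ with
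\[
\|q-Q\|_2\le\eps/m\qquad\text{and}\qquad\ph q\le2^{O(K\log K)}.
\]
\end{theorem}

\subsection{A softmax under heavy noise}

\begin{lemma}\label{lem:noise}
For every integer $\Gamma\ge K$, there is a number $\rho_0=\Theta(\Gamma^{-7})$, with $\rho_0\le1/(3200\Gamma^3)$, such that the following holds. For every $K$-bounded system, every $j$, and every $\rho\in[0,\rho_0]$, the function $T_\rho\Psi_j$ is within $L_2$ distance $2^{-\Gamma}$ of a real function of phase norm at most $14\cdot4^\Gamma$.
\end{lemma}

\begin{proof}
Note that $\Gamma\ge2$ and $m\le e^\Gamma$. Put $\theta=1/(40\Gamma)$, and let $H_i=\{t:|a_{it}|>\theta\}$ be the \emph{head} of row $i$. Since $\tanh^2s\ge s^2/2$ for $|s|\le1/2$, we have
\[
|H_i|\le2\Gamma/\theta^2\qquad\text{and}\qquad\sum_{t\notin H_i}a_{it}^2\le2\Gamma.
\]
We apply two random restrictions in turn.

\pparagraph{The first restriction makes the tails small.}
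Let $\rho_1=\theta^2/(2\Gamma)=1/(3200\Gamma^3)$. Take a $\rho_1$-random restriction, and let $V$ be its free set. After the restriction,
\[
Z_i(x)=Y_i(x)\,e^{r_i(x)},\qquad r_i(x)=\sum_{t\in V\setminus H_i}a_{it}x_t,
\]
where $Y_i>0$ depends only on the coordinates in $H_i\cap V$. In particular, $Y_0=1$ and $r_0=0$.

Take expectations over both $V$ and a uniform $x$. Since $\cosh s\le1+s^2$ for $|s|\le1$,
\[
\E[e^{\pm r_i/\theta}]=\prod_{t\notin H_i}\big(1-\rho_1+\rho_1\cosh(a_{it}/\theta)\big)\le\exp(2\Gamma\rho_1/\theta^2)=e.
\]
By Markov's inequality and a union bound,
\begin{equation}\label{eq:tails}
\Prob\big[\max_i|r_i|>1/4\big]\le2em\,e^{-10\Gamma}\le6e^{-9\Gamma}.
\end{equation}

Let $\omega_i=Y_i/(Y_0+\dots+Y_m)$. The restriction of $\Psi_j$ equals
\begin{equation}\label{eq:geom}
\frac{\omega_je^{r_j}}{1+\sum_i\omega_i(e^{r_i}-1)}.
\end{equation}
We need a substitute for $e^{r_i}-1$ that has bounded phase norm. Define
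\[
\lambda_i=\exp(\arcsin(\sin r_i))-1.
\]
This equals $e^{r_i}-1$ whenever $|r_i|\le\pi/2$. The power series of $\exp(\arcsin s)-1$ has nonnegative coefficients with sum $e^{\pi/2}-1<4$. Also $\ph{\sin r_i}\le1$. Hence $\ph{\lambda_i}\le4$.

Now truncate the geometric series for~\eqref{eq:geom}, and set
\[
f=\omega_j(1+\lambda_j)\sum_{d=0}^\Gamma\Big(-\sum_i\omega_i\lambda_i\Big)^d.
\]
If $\max_i|r_i|\le1/4$, then every $|\lambda_i|<0.29$, and $f$ differs from~\eqref{eq:geom} by at most $3^{-\Gamma}$. In all cases $|f|\le7\cdot4^\Gamma$, so the difference is at most $8\cdot4^\Gamma$. By~\eqref{eq:tails}, the mean square difference, over the restriction and over $x$, is at most
\[
9^{-\Gamma}+384\,(16e^{-9})^\Gamma\le4^{-\Gamma}.
\]
Let $\bar f$ be the average of $f$ over the first restriction. By convexity,
\begin{equation}\label{eq:fbar}
\|T_{\rho_1}\Psi_j-\bar f\|_2\le2^{-\Gamma}.
\end{equation}

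\pparagraph{The second restriction simplifies the heads.}
Fix the first restriction. Draw independent standard exponential variables $E_{s,i}$ for $0\le s\le\Gamma$ and $0\le i\le m$. Let $J_s(x)$ be the index $i$ that maximizes $Y_i(x)/E_{s,i}$. For each $x$, the indices $J_0(x),\dots,J_\Gamma(x)$ are independent with law $\omega(x)$. Thus $f$ is the expectation of the random function
\[
F(x)=\Ind[J_0(x)=j]\,(1+\lambda_j(x))\sum_{d=0}^\Gamma(-1)^d\prod_{s=1}^d\lambda_{J_s(x)}(x).
\]

Fix the variables $E_{s,i}$ as well. For each $s$, list all pairs $(i,\alpha)$, where $\alpha$ is an assignment to $H_i\cap V$, in decreasing order of $Y_i(\alpha)/E_{s,i}$. The first pair consistent with $x$ has index $J_s(x)$.

Take the product of these $\Gamma+1$ lists in lexicographic order, and discard the contradictory tuples. The result is an ordered list of conjunctions, each of width at most
\[
w=(\Gamma+1)\cdot2\Gamma/\theta^2=\Theta(\Gamma^4).
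\]
The first conjunction satisfied by $x$ determines all of $J_0(x),\dots,J_\Gamma(x)$.

Let $\rho_2=1/(4C_0w)$, and apply a $\rho_2$-random restriction. By Theorem~\ref{thm:switch}, the canonical decision tree has depth at least $d$ with probability at most $4^{-d}$. Its expected number of leaves is therefore at most $\sum_{d\ge0}2^d4^{-d}=2$.

On each leaf the indices $J_s$ are constant. So on that leaf, $F$ agrees with a function of phase norm at most $5\sum_{d\le\Gamma}4^d\le7\cdot4^\Gamma$. Leaves are subcubes, so Fact~\ref{fact:norm} gives $\ph{T_{\rho_2}F}\le14\cdot4^\Gamma$. Averaging over the $E_{s,i}$ and over the first restriction, we get $\ph{T_{\rho_2}\bar f}\le14\cdot4^\Gamma$.

Finally, put $\rho_0=\rho_1\rho_2$. For $\rho\le\rho_0$, the operator $T_{\rho/\rho_0}$ contracts both norms. By~\eqref{eq:fbar}, the function $T_{\rho/\rho_0}T_{\rho_2}\bar f$ is the required approximator.
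\end{proof}

\subsection{Recovering the low-degree part}

\begin{lemma}\label{lem:low}
For every $K$-bounded system and every $j$, the function $\Psi_j^{\le k}$ is within $L_2$ distance $2^{1-k}$ of a real function of phase norm $2^{O(k\log k)}$.
\end{lemma}

\begin{proof}
Let $\Gamma=\lceil C_2k\log k\rceil$ for a large constant $C_2$, and let $\rho_0$ be given by Lemma~\ref{lem:noise}. Put $d=3k$. Note that $\rho_0\le1/(16(d+1))$.

Consider the nodes $\nu_r=r\rho_0/d$ for $0\le r\le d$, and their Lagrange polynomials
\[
\Lambda_r(z)=\prod_{r'\ne r}\frac{dz/\rho_0-r'}{r-r'}.
\]
Let $\beta_r$ be the sum of the coefficients of $1,z,\dots,z^k$ in $\Lambda_r$. Expanding the product gives
\[
|\beta_r|\le(d/\rho_0)^k\,\frac{(d+1)!}{r!\,(d-r)!}.
\]
Hence
\[
W:=\sum_r|\beta_r|\le(d+1)2^d(d/\rho_0)^k\le(d+1)8^k\rho_0^{-2k}.
\]

The operator $\sum_r\beta_rT_{\nu_r}$ multiplies the part of degree $l$ by $\sum_r\beta_r\nu_r^l$. For $l\le d$ we have $z^l=\sum_r\nu_r^l\Lambda_r(z)$. So the multiplier is $1$ for $l\le k$, and $0$ for $k<l\le d$. For $l>d$, its absolute value is at most
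\[
W\rho_0^{d+1}\le(d+1)\rho_0\,(8\rho_0)^k\le2^{-k}.
\]
Since $\|\Psi_j\|_2\le1$, we conclude that
\[
\Big\|\Psi_j^{\le k}-\sum_r\beta_rT_{\nu_r}\Psi_j\Big\|_2\le2^{-k}.
\]

Replace each $T_{\nu_r}\Psi_j$ by its approximator from Lemma~\ref{lem:noise}. This adds error at most $W2^{-\Gamma}$. As $\log W=O(k\log\Gamma)$, the added error is at most $2^{-k}$ once $C_2$ is large enough. The resulting function has phase norm at most $14W4^\Gamma=2^{O(k\log k)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:approx}}

Write $g_R=\Psi_j^{\star R}$. This function does not depend on $x_R$, so $\widehat{g_R}(S)=0$ whenever $S$ meets $R$. By Cauchy--Schwarz,
\[
\widehat Q(S)^2\le\Prob[\bR\cap S=\emptyset]\cdot\E_{\bR}[\widehat{g_{\bR}}(S)^2]=(1-p)^{|S|}\E_{\bR}[\widehat{g_{\bR}}(S)^2].
\]
Summing over $|S|>k$ gives $\|Q-Q^{\le k}\|_2\le e^{-pk/2}\le e^{-2L}$.

Each $g_R$ comes from a $K$-bounded system, so Lemma~\ref{lem:low} provides an approximator for $g_R^{\le k}$. Let $q$ be the average of these approximators over $\bR$. Then $\ph q\le2^{O(K\log K)}$, and
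\[
\|q-Q\|_2\le e^{-2L}+2^{1-k}\le e^{-L}\le\eps/m.\tag*{$\qed$}
\]

\section{Proof of Theorem~\ref{thm:sandwich}}\label{sec:sandwich}

If $n\le K$, take $f_\pm=\Ind_P$, which has phase norm at most $2^n$. Otherwise, write $P$ as in Section~\ref{sec:moll}. Let $\chi_j=\Ind[\ell_j>0]$ indicate that the $j$-th facet is violated, and let $N=\sum_j\chi_j$. Throughout, $\bR$ is a $p$-random subset of $[n]$.

\pparagraph{The lower function.}
Use the system with shift $L$, and let $G=\E_{\bR}[\Psi_0^{\uparrow\bR}]$. By Lemma~\ref{lem:moll} and Corollary~\ref{cor:avg},
\[
\E[G]\ge\E[\Ind_P]-10\eps.
\]
We have $\chi_j\le e^{\ell_j}=e^{-L}Z_j$, and $\Psi_0^{\uparrow R}$ does not depend on $x_R$. Averaging over $x_R$ first, we get for every $R$ that
\[
\E[N\Psi_0^{\uparrow R}]\le e^{-L}\E\Big[\sum_{j=1}^mZ_j^{\uparrow R}\Psi_0^{\uparrow R}\Big]\le e^{-L}.
\]
Hence $\E[NG]\le\eps^2$.

Let $g$ be the approximator for $G$ from Theorem~\ref{thm:approx}, and define
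\[
f_-=2g-g^2-\eps^{-1}Ng^2-\eps.
\]
On $P$ we have $N=0$, so $f_-\le2g-g^2\le1$. Outside $P$ we have $N\ge1$, so $f_-\le2g-\eps^{-1}g^2-\eps\le0$. Thus $f_-\le\Ind_P$ everywhere.

Since $0\le G\le1$ and $\|g-G\|_2\le\eps/m$, we have
\begin{align*}
\E[2g-g^2]&=1-\|1-g\|_2^2\ge1-(\|1-G\|_2+\eps/m)^2\ge\E[G]-2\eps,\\
\E[Ng^2]&\le2\E[NG^2]+2m\|g-G\|_2^2\le3\eps^2.
\end{align*}
Therefore $\E[f_-]\ge\E[\Ind_P]-16\eps$.

\pparagraph{The upper function.}
Now use the system with shift $-L$, and let $Q_j=\E_{\bR}[\Psi_j^{\downarrow\bR}]$ for $0\le j\le m$. These functions are nonnegative and sum to $1$. By Lemma~\ref{lem:moll} and Corollary~\ref{cor:avg},
\[
\E[Q_0]\le\E[\Ind_P]+10\eps.
\]
For $j\ge1$ we have $1-\chi_j\le e^{-\ell_j}=e^{-L}/Z_j$ and $\Psi_j^{\downarrow R}\le Z_j^{\downarrow R}$. Again averaging over $x_R$ first,
\[
\E[(1-\chi_j)\Psi_j^{\downarrow R}]\le e^{-L}\E[Z_j^{\downarrow R}/Z_j]=e^{-L}.
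\]
Consequently the function
\[
X=1-\sum_{j=1}^m\chi_jQ_j=Q_0+\sum_{j=1}^m(1-\chi_j)Q_j
\]
takes values in $[0,1]$ and satisfies $\E[X]\le\E[\Ind_P]+10\eps+me^{-L}\le\E[\Ind_P]+11\eps$.

Let $q_j$ be the approximator for $Q_j$ from Theorem~\ref{thm:approx}, and define
\[
f_+=\Big(1-\sum_{j=1}^m\chi_jq_j\Big)^2.
\]
This function is nonnegative and equals $1$ on $P$, so $f_+\ge\Ind_P$. By the triangle inequality,
\[
\E[f_+]\le(\|X\|_2+\eps)^2\le\E[X]+3\eps\le\E[\Ind_P]+14\eps.
\]

\pparagraph{The norms.}
The two estimates give $\E[f_+-f_-]\le30\eps$. Each $\chi_j$ has phase norm $O(n\log2n)$, by Fact~\ref{fact:half}. The functions $g$ and $q_j$ have phase norm $2^{O(K\log K)}$, and both $m$ and $1/\eps$ are at most $2^K$. Submultiplicativity now gives $\ph{f_\pm}\le n^32^{O(K\log K)}$. \qed

\section{Proof of Lemma~\ref{lem:hash}}\label{sec:hash}

By Lemma~\ref{lem:moll}, it suffices to show that $\bz'$ $O(\eps)$-fools the function $\Psi_0$ of every $K$-bounded system. In this section we can afford losses that are polynomial in $m$.

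Put $S=2mK$ and $\theta=\eps/(S\sqrt m)$. Let $H$ be the set of coordinates $t$ with $|a_{jt}|>\theta$ for some $j$. For $t\notin H$, let $v_t=(a_{1t},\dots,a_{mt})\in\R^m$. Using $\tanh^2s\ge s^2/2$ for $|s|\le1/2$ once more, we have
\[
|H|\le mS^3/\eps^2,\qquad\|v_t\|\le\eps/S,\qquad\sum_{t\notin H}\|v_t\|^2\le S,
\]
where $\|\cdot\|$ is the Euclidean norm. Since $B\ge(S/\eps)^8$, each of $|H|^2/B$, $|H|S/B$, and $3S^3/B$ is at most $\eps^2$.

Write $\Psi_0(x)=F(x_H,\sum_{t\notin H}x_tv_t)$, where
\[
F(x_H,v)=\frac1{1+\sum_jc_j(x_H)e^{v_j}},\qquad c_j(x_H)>0.
\]
Differentiation in $v$ follows the rule $\partial_i\Psi_j=\Psi_j(\Ind[i=j]-\Psi_i)$. So the absolute values of the first, second, and third partial derivatives of $F$ sum to at most $1$, $3$, and $13$ respectively.

For $b\in[B]$, put
\[
\bm U_b=\sum_{t\notin H,\ \bh(t)=b}\bsig_tv_t.
\]
Then $\Psi_0(\bz')=F(\bz'_H,\sum_b\by'_b\bm U_b)$.

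\pparagraph{Decoupling the large coordinates.}
Obtain $\by''$ from $\by'$ by resampling the coordinates in $\bh(H)$. By pairwise uniformity,
\[
\E\Big\|\sum_b(\by'_b-\by''_b)\bm U_b\Big\|^2=2\sum_{t\notin H}\|v_t\|^2\Prob[\bh(t)\in\bh(H)]\le2S|H|/B\le2\eps^2.
\]
So replacing $\by'$ by $\by''$ in the second argument of $F$ changes its expectation by $O(\eps)$.

Given $\bh$ and $\bsig$, the string $\by''$ is uniform and independent of $\bz'_H$. Moreover $\bz'_H$ is uniform whenever $\bh$ is injective on $H$, and injectivity fails with probability at most $|H|^2/B\le\eps^2$. It remains to compare $\sum_b\by''_b\bm U_b$ with $\sum_{t\notin H}\bu_tv_t$, for a fixed first argument $x_H$.

\pparagraph{Comparing the two sums.}
Fix $\bh$ and $\bsig$. In each sum, replace the random signs one at a time by independent standard Gaussians. By Taylor's theorem, each replacement changes the expectation of $F$ by at most a constant times the cubed norm of the corresponding vector.

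For centered Gaussian vectors $\bm g,\bm g'$ with covariance matrices $\Sigma,\Sigma'$, integration by parts gives
\[
\frac d{ds}\E F(x_H,\sqrt s\,\bm g+\sqrt{1-s}\,\bm g')=\frac12\sum_{i,j}(\Sigma_{ij}-\Sigma'_{ij})\E[\partial_i\partial_jF].
\]
Therefore the expectations of $F$ at the two sums differ by at most a constant times
\begin{equation}\label{eq:three}
\sum_{t\notin H}\|v_t\|^3+\sum_b\|\bm U_b\|^3+\Big\|\sum_b\bm U_b\bm U_b^\top-\sum_{t\notin H}v_tv_t^\top\Big\|_{\mathrm F}.
\end{equation}

We bound the three terms in expectation over $\bh$ and $\bsig$. The first is at most $\eps$. For the second, we have $\E\sum_b\|\bm U_b\|^2\le S$. By $4$-wise uniformity of $\bsig$ and pairwise uniformity of $\bh$,
\[
\E\sum_b\|\bm U_b\|^4\le\sum_{t\notin H}\|v_t\|^4+\frac{3S^2}B\le\frac{2\eps^2}S.
\]
Cauchy--Schwarz then gives $\E\sum_b\|\bm U_b\|^3\le\sqrt2\,\eps$.

The matrix in the third term equals
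\[
\sum_{t<t'}\Ind[\bh(t)=\bh(t')]\,\bsig_t\bsig_{t'}\,(v_tv_{t'}^\top+v_{t'}v_t^\top),
\]
where $t$ and $t'$ range outside $H$. Its summands are uncorrelated, so its expected squared Frobenius norm is at most $2S^2/B\le\eps^2$.

Thus~\eqref{eq:three} has expectation $O(\eps)$. This proves Lemma~\ref{lem:hash}, and with it Theorem~\ref{thm:main}. \qed

\end{document}
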